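# The single-pass threshold for submodular maximization under k matroid constraints is (1+o(1))k

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor 1+o(1), the best single-pass approximation ratio for submodular maximization under k matroid constraints. The previous bounds were Ω(k/log k) and about 4k. We give polynomial-time semi-streaming algorithms with ratio k+O(√k), and k+ε for linear objectives. Conversely, for large k no semi-streaming algorithm has ratio (1−ε)k, even for unweighted k-dimensional matching. For coverage objectives, that ratio requires $2^{\rho^{\Omega(1)}}$ bits, where ρ is the rank. Memory of this form is also necessary for ratio 2.9 under a single partition matroid.

## 1. Introduction

Elements arrive once, in adversarial order. The goal is to output a set that is independent in k given matroids and maximizes a non-negative submodular function f. Each matroid has its own independence oracle. An α-approximation has value at least OPT/α. Throughout, ρ bounds the size of feasible sets. An algorithm is *semi-streaming* if, for fixed k, its memory is ρ times polylogarithmic factors. A *k-matchoid* is the more general constraint with any number of matroids, each element belonging to at most k of them.

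### Previous results

**Algorithms for general k.** The best semi-streaming ratios were the following (see also [BFLS, Table 1]):

- $2k+2\sqrt{k(k-1)}-1$ for linear objectives [CK];
- $4k$ for monotone objectives [CK, CGQ];
- $2k+2\sqrt{k(k+1)}+1$ in general [FKK].

The local-ratio method does better for matchings [PaS, LW], for hypergraph matchings with one extra matroid [HS], and for two matroids [GJS]. Garg, Jordan and Svensson [GJS] conjectured that it gives k+ε for linear objectives and any k matroids. They also showed that their tool, matroid kernels, fails for k≥3.

**Hardness for general k.** Feldman, Norouzi-Fard, Svensson and Zenklusen [FNSZ22] proved that ratio o(k/log k) needs memory superpolynomial in k. Their hardness of k−ε applies only when the individual oracles are unavailable. They also achieved ratio 2+ε with memory $\mathrm{poly}(k^{\rho^2k},\varepsilon^{-\rho})$. They asked whether exponential dependence on ρ is necessary, even for one partition matroid.

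**Small k.** Ratio 2 is optimal for semi-streaming bipartite matching [AJX]. For monotone submodular matching the answer lies between 3 and 4.525 [HMY]. For one matroid and monotone f it lies between 3.139 [HMM] and 3.147 [FLNSZ]. The hard streams of [HMM] have length $\rho^{1+o(1)}$, so they say nothing about algorithms with, for example, $\rho^2$ memory.

### New results

**Theorem 1.** Given ρ and ε∈(0,1), there are polynomial-time single-pass algorithms for k-matchoid constraints with the following guarantees.

| Objective | Ratio | Stored elements |
|---|---|---|
| linear | $(1+\varepsilon)k$ | $O(\varepsilon^{-1}\rho\log^2(2\rho/\varepsilon))$ |
| monotone submodular | $(1+\varepsilon)(\sqrt k+1)^2$ | $O(\sqrt k\,\rho\log^2(2\rho/\varepsilon))$ |
| non-negative submodular | $(1+\varepsilon)(\sqrt{k+1}+1)^2$, in expectation | $O(\sqrt k\,\rho\log^2(2\rho/\varepsilon))$ |

In our lower bounds, the objective and matroids are known in advance on a public ground set. Only the subset that arrives is unknown, and the output must lie in that subset. Computation and randomness are free.

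**Theorem 2.** For every ε>0 and every sufficiently large k, there is c>0 such that the following holds for infinitely many n. Any single-pass algorithm that, with probability at least ε, finds a (1−ε)k-approximate maximum matching in simple n-vertex k-partite k-uniform hypergraphs uses at least $n^{1+c/\log\log n}$ bits.

**Theorem 3.** Let ε>0, and suppose that either

- (a) k is sufficiently large and α=(1−ε)k, or
- (b) k=1 and α=2.9.

There is c>0 such that the following holds for infinitely many ρ. Any single-pass algorithm that, with probability at least ε, α-approximates weighted coverage under k partition matroids uses at least $2^{\rho^c}$ bits. The ground set has at most $2^\rho$ elements.

Thus the optimal semi-streaming ratio is (1+o(1))k for cardinality, linear, monotone and non-monotone objectives alike. For submodular objectives, no memory polynomial in ρ and in the length of an element's name improves the leading constant, whatever its dependence on k.

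Theorem 1 gives the guarantee conjectured in [GJS]. Theorem 3(b) answers the memory question of [FNSZ22] up to the value of the exponent c. We do not determine that exponent, the lower-order term in the ratio, or the exact ratio for a fixed k≥3.

### Ideas and credit

Our forward pass is that of [GJS], with subsampling as in [FKK, LW]. The new part is an extraction rule that replaces matroid kernels (Lemma 4).

The lower bounds start from the idea in [FNSZ22] of revealing the useful element of a batch only after the batch has passed. Lemma 5 removes the logarithmic loss in that construction. A related two-choice construction appears in [TU]. The near-orthogonal directions in Section 4 come from [F+, GKK].

Theorem 8 turns a finite hard instance into a $2^{\rho^c}$ memory bound. Its coupling, with independent pasts and a shared future, follows the blueprints of [AJX]. Geometrically growing weights and linear charging of coverage are also used in [HMM]. The random permutations in Section 7 are modeled on [FNSZ23].

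Auxiliary notation is local to each section.

## 2. The algorithm

Discard loops. By adding free one-element matroids, assume each element lies in exactly k of the matroids $M_i$. Let $N_i$ and $r_i$ be the ground set and rank function of $M_i$. The parameters are β>0, δ>0 and p∈(0,1]. Put C=1+β.

The algorithm keeps a list S in order of arrival. Each stored e has a weight w(e), a gain g(e), and a height $h_i(e)$ in each of its matroids. For y>0 let

$$S_i(y)=\{e\in S\cap N_i: h_i(e)\ge y\}.$$

The current *price* of e in $M_i$ is the largest y with $e\in\mathrm{span}_i S_i(y)$, or 0 if there is none. Prices never decrease.

When e arrives, let $w(e)=f(S+e)-f(S)$. Let $\theta_i(e)$ be its prices at this moment, and put $\theta(e)=\sum_i\theta_i(e)$. Call e a *candidate* if $w(e)>\max\{\delta,C\theta(e)\}$. Store a candidate with probability p, and set

$$g(e)=w(e)-\theta(e),\qquad h_i(e)=\theta_i(e)+g(e).$$

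Every stored element satisfies $g(e)\ge(\beta/C)w(e)$.

**Lemma 4 (extraction).** For every S′⊆S, one can find in polynomial time a feasible T⊆S′ with w(T)≥g(S′).

*Proof.* Let $A_i(e,y)$ consist of the elements of $S'\cap N_i$ that precede e and have height at least y in $M_i$. By the definition of price,

$$e\notin\mathrm{span}_i A_i(e,y)\quad\text{for } y>\theta_i(e).\tag{1}$$

Scan S′ backwards, and let $T_e$ be the set chosen before the scan reaches e. Choose e unless, for one of its matroids,

$$e\in\mathrm{span}_i\big(A_i(e,h_i(e))\cup(T_e\cap N_i)\big).$$

In that case e *blames* one such i. The chosen set T is feasible.

Fix i and y>0. Cut $S'\cap N_i$ into a prefix and a suffix. Let A be the prefix elements of height at least y, and B the chosen suffix elements. Consider

$$\lambda=r_i(A)+|B|-r_i(A\cup B).$$

This is zero when the prefix or the suffix is empty. Move the cut forward past an element e, and now write $A=A_i(e,y)$ and $B=T_e\cap N_i$.

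- If $h_i(e)<y$ and e∉T, nothing changes.
- If $h_i(e)<y$ and e∈T, then $e\notin\mathrm{span}_i(A\cup B)$, because $A\subseteq A_i(e,h_i(e))$. So λ does not change.
- If $h_i(e)\ge y$ and e∈T, the change is $r_i(A+e)-r_i(A)-1\ge-1$. By (1), it is zero when $y>\theta_i(e)$.
- If $h_i(e)\ge y$ and e∉T, the change is $\mathbf 1[e\notin\mathrm{span}_iA]-\mathbf 1[e\notin\mathrm{span}_i(A\cup B)]\ge0$. It equals 1 when e blames i and $y>\theta_i(e)$, by (1) and because $A\supseteq A_i(e,h_i(e))$.

The changes sum to zero, so

$$\#\{e\text{ blaming }i:\theta_i(e)<y\le h_i(e)\}\le\#\{e\in T\cap N_i:y\le\theta_i(e)\}.$$

Integrating over y and summing over i gives $g(S'\setminus T)\le\theta(T)=w(T)-g(T)$. ∎

**Proof of Theorem 1.** Output the set T that Lemma 4 gives for S′=S. Submodularity gives $f(T)\ge f(\emptyset)+w(T)\ge f(\emptyset)+g(S)$. Hence

$$f(S)=f(\emptyset)+w(S)\le(C/\beta)f(T).\tag{2}$$

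Storing e increases $r_i(S_i(y))$ by one exactly when $\theta_i(e)<y\le h_i(e)$. Therefore $\int_0^\infty r_i(S_i(y))\,dy=g(S\cap N_i)$.

Let O be optimal. At most $r_i(S_i(y))$ elements of O have final price at least y in $M_i$. Let $\theta^+(o)$ be the sum of o's prices just after o is processed. Integrating over y and summing over i gives

$$\sum_{o\in O}\theta^+(o)\le k\,g(S)\le k f(T).\tag{3}$$

A non-candidate has $w(o)\le\delta+C\theta^+(o)$. A stored element has $\theta^+(o)\ge\theta(o)+kg(o)\ge w(o)$.

*Linear f.* Take p=1 and β=ε/2. By (3), $f(O)\le\rho\delta+Ckf(T)$.

*Submodular f.* Suppose p≥1/(Ck+1). Conditioned on the past, a candidate o satisfies

$$C\,\mathbb E\theta^+(o)\ge C\theta(o)+pCk\,(w(o)-\theta(o))\ge(1-p)w(o).$$

Thus every o satisfies $\mathbb E[\mathbf 1[o\notin S]\,w(o)]\le\delta+C\,\mathbb E\theta^+(o)$. Since $f(O\cup S)\le f(S)+w(O\setminus S)$, inequalities (2) and (3) give

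$$\mathbb Ef(O\cup S)\le\rho\delta+C(k+1/\beta)\,\mathbb Ef(T).$$

For monotone f, take p=1 and $\beta=1/\sqrt k$. The coefficient is $(\sqrt k+1)^2$.

For general f, take p=1/(Ck+1) and $\beta=\sqrt{k+1}/k$. We use [BFNS, Lemma 2.2]: if F is non-negative and submodular, and a random set S contains each element with probability at most p, then $\mathbb EF(S)\ge(1-p)F(\emptyset)$. Applying this to $F(S)=f(O\cup S)$ gives the coefficient

$$\frac{C(k+1/\beta)}{1-p}=(\sqrt{k+1}+1)^2$$

and additive error at most 2ρδ.

*Choosing δ.* Let μ≤OPT be the largest singleton marginal seen so far. If μ never becomes positive, ∅ is optimal. Run a copy of the algorithm for each integer power of two δ. A copy with δ≥μ has stored nothing and needs no memory. Discard a copy once δ≤εμ/(16ρ). At the end, use the smallest surviving δ, which satisfies 2ρδ≤ε·OPT/4. This gives the stated ratios.

*Memory.* There are $O(\log(2\rho/\varepsilon))$ nonempty copies. In each, the weights occupy $O(\log(2\rho/\varepsilon))$ intervals (x,2x]. Apply Lemma 4 to the set S′ of stored elements in one interval. It gives $2x\rho\ge g(S')\ge|S'|x\beta/C$, so $|S'|\le2\rho C/\beta$. ∎

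## 3. Trees whose rejected lines all meet

An *s-line* is a vector of s symbols. Two lines *meet* if they agree in some coordinate, and are *disjoint* otherwise. Lines are hyperedges of an s-partite hypergraph. Matchings of lines are the common independent sets of s partition matroids.

An *(m,s,p)-tree* assigns an s-line to every nonempty word of length at most p over $\mathbb Z_m$. Given a *path* $z\in\mathbb Z_m^p$, the lines of the words $z_1\cdots z_t$ are *accepted*. The lines of the words $z_1\cdots z_{t-1}a$ with $a\ne z_t$ are *rejected*. For every path, we require that the accepted lines be pairwise disjoint and that the rejected lines pairwise meet.

**Lemma 5.** Fix m≥2 and ε>0. For all large s there is an (m,s,p)-tree with (1−ε)s≤p≤s.

We use the Pippenger–Spencer theorem [PiS], in the following form (see [K]).

> For every r and δ>0, the following holds for all large Δ. Suppose a hypergraph has edges of size at most r and degrees at most Δ, and any two nodes share at most one edge. Then its edges can be partitioned into at most (1+δ)Δ matchings.

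Repeated singleton edges are harmless, since they can be padded with private nodes.

*Proof of Lemma 5.* Fix a small γ>0. We use n *main* coordinates, ⌈γn⌉ *patch* coordinates and one *clock* coordinate. Put

$$p=\lfloor(1-2\gamma)n\rfloor,\quad D_t=\lfloor(1-\gamma)n\rfloor-t,\quad r=\lceil2m/\gamma\rceil,\quad\eta^*=\gamma/(10m).$$

Note that $D_t\ge\gamma n$ for t<p. We construct the m lines of step t+1 knowing only $z_1,\dots,z_t$. This defines the whole tree.

**State.** We maintain an auxiliary hypergraph. Its nodes are the main coordinates and the lines rejected so far, so there are at most mn nodes. Its edges are called *cells*. A cell is a symbol available in one main coordinate. It contains that coordinate and some of the rejected lines that use the symbol. Initially, each coordinate has $D_0$ singleton cells.

Each node v has a counter $x_v$, starting at zero. After t steps, let $\Phi_t=\sum_v2^{x_v}$, where the sum is padded to mn terms with counters equal to zero. Put

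$$b_t=\log_2\Phi_t,\qquad\eta_t=\delta+b_t/(\gamma n).$$

Choose δ>0 small, and then n large, so that $e^{5m/\gamma}\eta_0\le\eta^*$. We maintain three invariants.

1. No accepted line uses a remaining cell. Cells have at most r nodes, and two nodes share at most one cell.
2. Every node has $D_t\le\deg v\le D_t+x_v$.
3. $\eta_t\le(1+5m/(\gamma n))^t\eta_0$. In particular, $\eta_t\le\eta^*$.

**Choosing matchings.** All degrees are at most $D_t+b_t$. Partition the cells into Q matchings, where $\gamma n\le Q\le(1+\delta)(D_t+b_t)$. Each node is missed by at most a fraction $1-D_t/Q\le\eta_t$ of them.

By Markov's inequality, at most a third of the matchings miss more than $3\eta_tmn$ nodes. At most a third miss a set of nodes with $\sum2^{x_v}>3\eta_t\Phi_t$. Choose m distinct matchings $F_a$, $a\in\mathbb Z_m$, with neither defect.

**The new lines.** In main coordinate j, line $L_a$ uses the cell of $F_a$ containing j, if there is one. Its clock symbol is t+1. Thus $L_a$ meets every rejected line covered by $F_a$.

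For each rejected line missed by $F_a$, perform a *patch*. Choose a patch coordinate in which neither line has yet taken part in a patch, and copy the old line's symbol there into $L_a$. Fill all remaining entries of $L_a$ with fresh symbols.

A line takes part in at most $3\eta^*mn$ patches when it is created. Through the current step it takes part in at most $m(b_t+1)\le\eta^*mn$ further patches, by the counter update below. So two lines together exclude at most 0.8γn patch coordinates, and patching is always possible.

**Update.** Increase by one the counter of every node missed by at least one $F_a$. Then $\Phi_{t+1}\le(1+3m\eta_t)\Phi_t$. So $b_{t+1}\le b_t+5m\eta_t$, which preserves invariant 3.

Now read $a=z_{t+1}$ and delete the cells of $F_a$. Each other $F_{a'}$ has at least (1−0.3γ)n cells. At most mn/r≤γn/2 of these have r nodes. Insert the new rejected line $L_{a'}$ as a node into exactly $D_{t+1}$ cells of $F_{a'}$ that have fewer than r nodes.

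Each $F_{a'}$ is a matching, and different matchings share no cell, so invariant 1 holds. An old node either loses one cell or has its counter increased, so invariant 2 holds.

**Verification.** Rejected lines from the same step meet in the clock coordinate. Rejected lines from different steps meet in a cell or a patch. Accepted lines share no cell and no clock symbol. They share no patch symbol either, since such a symbol belongs to at most two lines, the older of which is rejected.

Finally, take the largest n with n+⌈γn⌉+1≤s, and pad the lines with fresh symbols. Then p/s tends to (1−2γ)/(1+γ), which exceeds 1−ε for small γ. ∎

## 4. Hiding a large matching

A tree has only m choices per step, and an algorithm can remember all of them. We now make the number of choices arbitrarily large while keeping k fixed.

We use a standard consequence of Hoeffding's inequality. For fixed γ>0, there are $2^{\Omega(d)}$ vectors in $\{\pm1\}^d$ whose pairwise inner products have absolute value at most γd. Call such a set a *γ-code*.

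**Proposition 6.** For ε>0 and all sufficiently large k, there is P such that the following holds for all large d. There are an alphabet Σ of size $2^{\Omega(d)}$, a number $R=d^{\Theta(d)}$, and a k-partite hypergraph on Θ(R) vertices. Each hyperedge has a round in [P]. For each $z\in\Sigma^P$ there are sets $H_t(z)$ of round-t hyperedges and a set K(z) of hyperedges such that:

- (a) $\bigcup_tH_t(z)$ is a matching of size R.
- (b) Every matching in K(z) has size at most (1+ε)R/k.
- (c) If $z'_s=z_s$ for all s<t and $z'_s\ne z_s$ for all s≥t, then $H_t(z')\subseteq K(z)$.

The implied constants depend only on ε and k.

*Proof.* Fix a small η>0, and let $m=\lceil\eta^{-2}\rceil$ and s′=⌊ηk⌋. Lemma 5 gives a *main* (m,k−2s′,p)-tree with (1−3η)k≤p≤k, and an *auxiliary* (m,s′,p′)-tree with p′≥ηk/2.

The rounds are the pairs (b,τ)∈[p]×[p′+1] in lexicographic order, so P=p(p′+1). Choose γ>0 with $4m\gamma P\,m^{p+1}\le\eta$, and let Σ be a γ-code of length d. Write $u_{b,\tau}=z_{(b,\tau)}$ for τ≤p′, and $v_b=z_{(b,p'+1)}$.

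**Labels.** Let $Y=(\mathbb Z_{md})^d$. For v∈Σ and y∈Y define

$$a_v(y)=\big\lfloor(\langle v,y\rangle\bmod md)/d\big\rfloor\in\mathbb Z_m.$$

Then $a_v(y+jv)=a_v(y)+j$. Call y *v-stable* if $a_v(y+jv')=a_v(y)$ for every v′∈Σ∖{v} and 0≤j<m. These shifts change ⟨v,y⟩ by at most mγd. Also, ⟨v,y⟩ is uniform modulo md for uniform y. So at most a 2mγ fraction of Y is not v-stable.

**Copies.** Take vertex-disjoint copies of the trees as follows.

- A copy Main(x,y,j,τ) of the main tree, for all x,y∈Y, 0≤j<m and τ∈[p′]. Its path under z is $(a_{v_1}(x),\dots,a_{v_p}(x))$.
- Copies Left(b,x,i,y) and Right(b,x,i,y) of the auxiliary tree, for all b∈[p], x,y∈Y and $i\in\mathbb Z_m$. Their path under z is $(a_{u_{b,1}}(y),\dots,a_{u_{b,p'}}(y))$. They are *active* if $a_{v_b}(x)=i$.

There are $G=mp'|Y|^2$ main copies. Put R=pG.

For τ≤p′, the set $H_{(b,\tau)}(z)$ has one hyperedge for each (x,y,j). With $i=a_{v_b}(x)$, this hyperedge concatenates

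1. the b-th accepted line of Main(x,y,j,τ),
2. the τ-th accepted line of Left$(b,\,x+jv_b,\,i,\,y)$, and
3. the τ-th accepted line of Right$(b,\,x+jv_b,\,i,\,y+u_{b,\tau})$.

Set $H_{(b,p'+1)}(z)=\emptyset$. The hypergraph is the union of these sets over all z. The copies that a hyperedge uses determine its round.

**(a)** For fixed $v_b$, the map $(x,j)\mapsto(x',i)=(x+jv_b,a_{v_b}(x))$ is injective, because $j\equiv a_{v_b}(x')-i\pmod m$. So each copy is used at most once at each depth, and always with an accepted line. The R hyperedges are therefore disjoint.

**(b)** Call Main(x,y,j,τ) *bad* if x or y is unstable for some entry of z. Let K(z) consist of the hyperedges that use a rejected main line, a rejected line of an active auxiliary copy, or a bad main copy.

A matching uses at most one rejected line from each copy. So it has at most G hyperedges of the first kind, and at most $2p|Y|^2\le4\eta G$ of the second. There are at most 4mγPG bad copies, each with at most $m^{p+1}$ lines. So the matching has at most ηG hyperedges of the third kind. In total, for small η, its size is at most

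$$(1+5\eta)G\le\frac{1+5\eta}{1-3\eta}\cdot\frac Rk\le(1+\varepsilon)\frac Rk.$$

**(c)** Take the hyperedge of $H_{(b,\tau)}(z')$ indexed by (x,y,j), and suppose its main copy is not bad under z. Let v,u be the entries $v_b,u_{b,\tau}$ of z, and let v′≠v and u′≠u be those of z′. Since z and z′ agree on earlier rounds, the words of all three lines follow their paths under z, except possibly in the last letter.

If $i=a_{v'}(x)$ differs from $a_v(x)$, the main line is rejected. Otherwise, stability gives $a_v(x+jv')=a_v(x)=i$, so both auxiliary copies are active. The last letters of their lines are $a_{u'}(y)$ and $a_{u'}(y)+1$, which differ. The corresponding path letters are $a_u(y)$ and $a_u(y+u')$, which are equal by stability. So at least one auxiliary line is rejected. ∎

## 5. Memory, and the proof of Theorem 2

All our streams have the following form. There is a fixed finite set of *objects*. Each object e has a round t(e)∈[P] and a *guess* $z^e\in\Sigma^P$. Draw z uniformly from $\Sigma^P$, and give every object an independent uniform *tag* in [B].

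Round t presents, with their tags, the round-t objects whose guesses satisfy $z^e_{<t}=z_{<t}$. An object is *lucky* if $z^e_s=z_s$ for some s≥t(e). An output is *valid* if all its (object, tag) pairs were presented.

**Lemma 7.** For all P and ε>0 there is B such that the following holds for every integer h≥1. An algorithm with h|Σ| bits of memory produces a valid output with more than P²(h−1) lucky objects with probability at most ε. This holds even if it is told z after the stream ends.

*Proof.* Let η=ε/(2P²), and choose B with $B^\eta\ge4/\eta$. The event implies that, for some t≤s, the output is valid and includes h round-t objects with $z^e_s=z_s$.

Fix t and s. Also fix the algorithm's coins, the tags of the other rounds, and all entries of z except $z_s$. The memory state after round t now depends only on the round-t tags. The output depends only on this state and on $z_s$.

For a state ξ and a value a∈Σ, consider the resulting output. Take its first h pairs that involve distinct round-t objects with $z^e_s=a$. Call a a *success for ξ* if these pairs exist and their tags are correct.

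For fixed ξ, different values of a involve different objects. So ξ has at least η|Σ| successes with probability at most $2^{|\Sigma|}B^{-h\eta|\Sigma|}$. By a union bound, some state has that many with probability at most $(4B^{-\eta})^{h|\Sigma|}\le\eta$.

Otherwise, the independent value $z_s$ is a success for the actual state with probability at most η. Summing 2η over all pairs (t,s) proves the lemma. ∎

**Proof of Theorem 2.** Apply Proposition 6 with k−1 coordinates. The objects are the triples (t,w,e) such that $w\in\Sigma^{t-1}$ and $e\in H_t(z')$ for some z′ extending w. Fix one such z′ as the object's guess.

Present an object as its hyperedge e with a k-th vertex appended, namely the pair (first vertex of e, tag). This gives a simple hypergraph on n=Θ(R) vertices. Given z, a presented hyperedge determines its object and tag.

By (a), the stream contains a matching of size R. By (c), every presented unlucky object has its hyperedge in K(z). Apply Lemma 7 with h=⌈εR/(kP²)⌉. Except with probability ε, an algorithm with h|Σ| bits outputs no valid matching larger than

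$$(1+\varepsilon)\frac R{k-1}+\varepsilon\frac Rk.$$

Since d=Θ(log n/log log n), we have $h|\Sigma|=n^{1+\Omega(1/\log\log n)}$. Rescaling ε completes the proof. ∎

## 6. From a finite instance to exponential memory

Let $\varphi(q)=1-q+q\ln q$, with φ(0)=1. Maximizing $1-e^{-s}-qs$ over s shows that

$$1-e^{-s}\le\varphi(q)+qs\qquad(s\ge0,\ 0\le q\le1).\tag{4}$$

A *scheme* consists of a finite alphabet Σ, a horizon P, and the following finite data. Below, z and z′ are independent and uniform in $\Sigma^P$.

- **Items.** Each item i has a round t(i) and a k-line. For each z there is a set H(z) of items with pairwise disjoint lines. We require $\pi_i=\Pr[i\in H(z)]>0$. Item i is *offered under z* if $i\in H(\tilde z)$ for some $\tilde z$ that agrees with z before round t(i).
- **Targets.** Each target v has a weight $\mu_v\ge0$. For each z it has an *owner* $o_v(z)$, which is an item or nothing, and a number $q_v(z)\in[0,1]$.

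Writing $z'_{<t}z_{\ge t}$ for concatenation, define

$$r_i(z)=\frac1{\pi_i}\sum_v\mu_v\,\mathbb E_{z'}\Big[\mathbf 1[o_v(z')=i]\;q_v\big(z'_{<t(i)}z_{\ge t(i)}\big)\Big].$$

Let ν(z) be the maximum of $\sum_i r_i(z)$ over sets of items that are offered under z and have pairwise disjoint lines. Put

$$W=\sum_v\mu_v\Pr[v\text{ has an owner}],\qquad U=\mathbb E\Big[\nu(z)+\sum_v\mu_v\varphi(q_v(z))\Big].$$

Here W will measure the optimum, and U will bound the value that an algorithm can obtain.

**Theorem 8.** If some scheme has αU<W, then the conclusion of Theorem 3 holds for this k and α, and for every ε>0.

We first construct exponentially many labelings of a set of polynomial size. Identify Σ with $\mathbb Z_A$.

**Lemma 9.** Fix A and δ>0. For all large n there are sets X and Ω with $n^2\le|X|\le n^{O(1)}$ and $2^{\Omega(n)}\le|\Omega|\le2^n$, with the following properties. Each σ∈Ω has a labeling $a_\sigma:X\to\mathbb Z_A$ with classes of equal size, and a non-negative X×X matrix $\Gamma_\sigma$, such that:

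1. Every row and every column of $\Gamma_\sigma$ sums to at most 1/A on each class of $a_\sigma$.
2. The entries of $\Gamma_\sigma$ sum to at least (1−δ)|X|.
3. All but δ|X| points x, called *σ-good*, satisfy the following for every σ′≠σ:
$$\sum_{u:\,a_\sigma(u)\ne a_\sigma(x)}\Gamma_{\sigma'}(x,u)\le\delta.$$

*Proof.* Put η=δ/6 and γ=η/(4A). Choose an integer $w\ge8A/\eta^3$, and then a sufficiently large constant j. Let Ω be a γ-code of length n.

A *literal* is a pair (b,s)∈[n]×{±1}. Its σ-value is $s\sigma_b$. A point x∈X consists of a sequence of j literals and an offset $x_0\in\mathbb Z_{Aw}$. Let $S_\sigma(x)$ be the sum of the σ-values of its literals, and set

$$a_\sigma(x)=\big\lfloor((x_0+S_\sigma(x))\bmod Aw)/w\big\rfloor.$$

The offset makes the classes equal in size.

Call x σ-good if $|S_\sigma(x)|\le\gamma j$ and $x_0+S_\sigma(x)$ is more than ηw away from every multiple of w. The fraction of other points is at most $1/(\gamma^2j)+2\eta+1/w\le4\eta$.

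For 0≤d<A, a *(σ′,d)-move* from x chooses dw of its j positions uniformly at random. It replaces their literals by independent uniform literals of σ′-value +1. Let u be the result.

Suppose x is σ-good. Then $S_\sigma(u)-S_\sigma(x)$ has variance at most 2Aw. Its mean is within 2γAw=ηw/2 of dw if σ′=σ, and within ηw/2 of zero otherwise. By Chebyshev's inequality, except with probability $8A/(\eta^2w)\le\eta$,

$$a_\sigma(u)=\begin{cases}a_\sigma(x)+d&\text{if }\sigma'=\sigma,\\ a_\sigma(x)&\text{if }\sigma'\ne\sigma.\end{cases}\tag{5}$$

Now apply a (σ,d)-move to a uniform x. Conditioned on its number of σ-positive literals, u is uniform. That number has law dw+Bin(j−dw,½). For large j, this law is within total variation distance η of Bin(j,½). So u is within distance η of uniform.

Start from the transition matrix of the (σ,d)-move. Scale each column of sum greater than 1 down to sum 1, which removes mass at most η|X|. Then zero the entries with $a_\sigma(u)\ne a_\sigma(x)+d$. By (5), this removes at most a further 5η|X|.

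Let $\Gamma_\sigma$ be the average of these A matrices. Only one d connects any given ordered pair of classes, which gives property 1. The mass estimate gives property 2, and (5) gives property 3. ∎

**Proof of Theorem 8.** Fix a large integer L and a small δ>0, and apply Lemma 9. Constants in O(δ) depend only on the scheme.

The stream has rounds (t,ℓ)∈[P]×[L] in lexicographic order, and its hidden sequence is $\omega\in\Omega^{PL}$. For $x,u\in X^P$ put

$$a_\omega(x)=\big(a_{\omega_{t,L}}(x_t)\big)_{t\in[P]},\qquad\Gamma_\omega(x,u)=\prod_t\Gamma_{\omega_{t,L}}(x_t,u_t).$$

Let $N=|X|^P$. Every row and column of $\Gamma_\omega$ sums to at most $A^{-P}$ on each class of $a_\omega$. The total mass is at least (1−Pδ)N. Hence the block between any two classes has mass at least $N(A^{-P}-P\delta)$.

**Elements and constraints.** The objects are the tuples (ω′,x,ℓ,i) with $\omega'\in\Omega^{PL}$, $x\in X^P$, ℓ∈[L] and $i\in H(a_{\omega'}(x))$. Such an object has guess ω′ and round (t(i),ℓ). Its line is the line of i, written in a private copy of the symbols indexed by (x,ℓ).

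The ground set consists of all (object, tag) pairs, and the stream is as in Section 5. A set is feasible if its lines are pairwise disjoint. The lines and the objective ignore tags.

**Objective.** For each target v, each $u\in X^P$ and each ω′, independently, let (v,u) *pick* at most one object with guess ω′. It picks (ω′,x,ℓ,i) with probability

$$\mathbf 1[o_v(a_{\omega'}(u))=i]\;\frac{\Gamma_{\omega'}(x,u)}{L\pi_i}.$$

By the column bound, these probabilities sum to at most 1/L for each fixed ℓ. So the experiment is well defined. Set

$$f(T)=L\sum_{v,u}\mu_v\Pr[(v,u)\text{ picks some object of }T].$$

This is a weighted coverage function, whose universe consists of the triples (v, u, outcome of the picks). It does not depend on ω.

**The optimum.** The objects with guess ω are all presented, and they form a feasible set. By the block estimate, their value is at least

$$LN(A^{-P}-P\delta)\sum_v\mu_v\sum_{z,z':\,o_v(z')\in H(z)}\frac1{\pi_{o_v(z')}}=LN\,(W-O(\delta)).$$

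**Unlucky solutions.** Let T be a feasible set of presented unlucky objects. All its objects with a given guess ω′ belong to one round, namely the first round in which ω′ differs from ω. So (v,u) picks one of them with probability $p_{\omega'}\le1/L$.

Put $s=\sum_{\omega'}p_{\omega'}$. By independence, (v,u) picks some object of T with probability

$$1-\prod_{\omega'}(1-p_{\omega'})\le1-e^{-sL/(L-1)}\le\frac L{L-1}(1-e^{-s}).$$

Apply (4) with $q=q_v(a_\omega(u))$, and sum over (v,u). This gives

$$(1-1/L)f(T)\le LN\,\mathbb E\sum_v\mu_v\varphi(q_v(z))+\sum_{e\in T}\hat r(e),\tag{6}$$

where, for e=(ω′,x,ℓ,i),

$$\hat r(e)=\frac1{\pi_i}\sum_v\mu_v\sum_u\Gamma_{\omega'}(x,u)\,\mathbf 1[o_v(a_{\omega'}(u))=i]\;q_v(a_\omega(u)).$$

Call x good if every $x_t$ is $\omega_{t,L}$-good. Suppose x is good, and write t=t(i) and $z=a_\omega(x)$.

Since e is presented, $a_\omega$ and $a_{\omega'}$ agree in the coordinates before t. In particular, i is offered under z. Since e is unlucky, property 3 applies in every coordinate from t on. Therefore, outside a set of u of $\Gamma_{\omega'}(x,\cdot)$-mass at most Pδ,

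$$a_\omega(u)=a_{\omega'}(u)_{<t}\,z_{\ge t}.$$

The row bound now gives $\hat r(e)\le r_i(z)+O(\delta)$.

So the objects of T in a copy (x,ℓ) with x good contribute at most $\nu(a_\omega(x))+O(\delta)$ to (6). At most PδLN copies are not good, and each contributes O(1). Hence

$$(1-1/L)f(T)\le LN\,(U+O(\delta)).$$

For large L and small δ, no such T is an α-approximation.

**Memory.** Apply Lemma 7 with alphabet Ω, horizon PL, h=1 and error ε/2. An algorithm with |Ω| bits succeeds with probability at most ε/2.

Feasible sets have size at most ρ:=LN·(number of items), and $n^2\le\rho\le n^{O(1)}$. Thus $|\Omega|\ge2^{\rho^c}$ for some c>0. The ground set has size $2^{O(n)}\le2^\rho$. ∎

## 7. Proof of Theorem 3

### (a) Many matroids

Apply Proposition 6, and fix d so large that P/|Σ|≤ε/k. The items are the triples i=(t,w,e) defined as in the proof of Theorem 2, with round t and line e. Let

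$$H(z)=\{(t,z_{<t},e):t\in[P],\ e\in H_t(z)\}.$$

Create one target for each item i, of weight $\mu_i=\pi_i/\Pr[z\text{ extends }w]$. Its owner is i if z extends w, and it has no owner otherwise. Let $q_i(z)=0$ if z extends w and e∉K(z). Let $q_i(z)=1$ otherwise.

Then $W=\sum_i\pi_i=R$. If i is offered under z, then z extends w, and $r_i(z)=\mathbf 1[e\in K(z)]$. So ν(z)≤(1+ε)R/k by Proposition 6(b). By Proposition 6(c),

$$\sum_i\mu_i\,\mathbb E\varphi(q_i(z))=\sum_i\pi_i\Pr[e\notin K(z)\mid z\text{ extends }w]\le\frac{RP}{|\Sigma|}.$$

Thus U≤(1+2ε)W/k. Rescale ε and apply Theorem 8. ∎

### (b) One partition matroid

Fix integers J and Λ and a rational θ∈(0,1). There are epochs b=0,…,Λ−1, each with J+1 rounds. The first J rounds of an epoch generate a uniform permutation of [J], each round choosing the next entry from those that remain. The last round says "continue" with probability θ and "stop" otherwise. A uniform alphabet of suitably divisible size implements these choices. Let T be the first epoch that says stop, or Λ if none does.

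The items are the pairs (b,a) with a∈[J]. Item (b,a) belongs to round a of epoch b, and its line is the single symbol a. Let H(z)={(T,a):a∈[J]}, or ∅ if T=Λ. So $\pi_{(b,a)}=\theta^b(1-\theta)$.

The targets are the pairs (b,v) with v∈[J], of weight $\theta^{-b}$. Fix numbers $c_1,\dots,c_J\in(0,1]$.

- If T<b, target (b,v) has no owner, and q=1.
- If T≥b and v is the a-th entry of the permutation of epoch b, its owner is (b,a), and $q=\min\{1,c_a\theta^{b-T}\}$.

Since $\Pr[T\ge b]=\theta^b$, we have W=ΛJ.

Suppose (b,a) is offered under z, so that T(z)≥b. In the definition of $r_{(b,a)}(z)$, condition on the part of z′ before this item's round. Only the event T(z′)≥b contributes, and it has probability $\theta^b$. On that event, the target that (b,a) owns under z′ is uniform among the J−a+1 remaining targets of the epoch. Under the concatenated sequence, these targets occupy positions a,…,J, and the stopping epoch is T(z). Hence

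$$r_{(b,a)}(z)\le\frac{\theta^{-T(z)}}{1-\theta}\,\bar c_a,\qquad\text{where }\bar c_a=\frac{c_a+\dots+c_J}{J-a+1}.$$

A set of items with disjoint lines has at most one item for each a. Also, $\mathbb E\,\theta^{-T}=\Lambda(1-\theta)+1$. Therefore

$$\frac UW\le\frac1J\sum_a\left[\frac1\Lambda\sum_b\mathbb E\big[\varphi(\min\{1,c_a\theta^{b-T}\})\mid T\ge b\big]+\Big(1+\frac1{\Lambda(1-\theta)}\Big)\bar c_a\right].$$

Let Λ→∞ and then θ→1. Averaged over b, the conditional law of $\theta^{b-T}$ converges to the law with density $y^{-2}$ on [1,∞). For 0<c≤1,

$$\int_1^{1/c}\varphi(cy)\,y^{-2}\,dy=\varphi(c)-\frac c2\ln^2c.$$

So the bound on U/W tends to

$$\frac1J\sum_a\Big[\varphi(c_a)-\frac{c_a}2\ln^2c_a+\bar c_a\Big].$$

Take $c_a=Q((J-a+1)/J)$, where $Q(s)=\exp(-\sqrt{2\ln(1/s)})$, and let J→∞. The average of the $\bar c_a$ tends to

$$\int_0^1\frac1s\int_0^sQ(y)\,dy\,ds=\int_0^1Q(s)\ln(1/s)\,ds=\int_0^1\frac{Q(s)}2\ln^2Q(s)\,ds.$$

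This cancels the middle term. Substituting $s=e^{-x^2/2}$ and integrating by parts, the remaining term is

$$\int_0^1\varphi(Q(s))\,ds=1-\int_0^\infty e^{-x-x^2/2}\,dx=0.3443\ldots<\frac1{2.9}.$$

So some finite choice of J, θ and Λ gives 2.9·U<W, and Theorem 8 applies. ∎
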